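# Genus two surface groups in higher rank lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every lattice, uniform or not, in a simple linear Lie group of real rank at least three contains the fundamental group of the closed surface of genus two. The same holds in rank two, with six possible exceptions. The surface groups are quasi-isometrically embedded. In $\mathrm{SL}_n(\mathbb R)$, $n\ge4$, and in most other classical groups, they are also Zariski dense.

## 1. Introduction

Two questions lie behind the work of Long–Reid [LR] and Hillen [Hi]. Does every higher rank lattice contain a closed hyperbolic surface group? If so, how does the least genus of such a subgroup, the *systolic genus*, depend on the lattice?

### Previous results

These are the best results known to me. The literature is quoted from memory.

*Existence.* Kahn and Marković [KM] found surface subgroups in all uniform lattices of $\mathrm{PSL}_2(\mathbb C)$. Hamenstädt [Ha] extended this to the rank one groups other than $\mathrm{SO}(2m,1)$, and a preprint of Kahn and Rao treats that case. Kahn, Labourie and Mozes [KLM] treated uniform lattices in complex semisimple groups and some other groups. Their hypotheses exclude split groups such as $\mathrm{SL}_n(\mathbb R)$. None of these theorems bounds the genus independently of the lattice.

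Many particular families of lattices in split groups contain Zariski dense surface subgroups, by work of Long–Reid–Thistlethwaite, Long–Thistlethwaite, Audibert, and Audibert–Douba–Lee–Marquis. For others, such as the uniform lattices of $\mathrm{SL}_p(\mathbb R)$ defined by division algebras of odd prime degree, I know of no published construction of any surface subgroup.

*Genus.* For closed hyperbolic manifolds, the systolic genus tends to infinity with the systole [Bel]. Long and Reid constructed particular sequences of lattices in $\mathrm{SL}_3(\mathbb R)$ with unbounded systole and bounded systolic genus. Hillen constructed such sequences in $\mathrm{SL}_8(\mathbb R)$ that contain a fixed hyperbolic 3-manifold group. Genus bounds in some other commensurability classes follow from embeddings of right-angled Artin groups [W].

### New results

Let $S$ be the closed orientable surface of genus two. "Simple" means that the real Lie algebra is simple, so complex groups are included.

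**Theorem A.** *Let $G$ be a connected linear simple Lie group of real rank at least $2$ whose restricted root system is not $A_2$ or $G_2$. Then every lattice in $G$ contains a copy of $\pi_1(S)$ that is quasi-isometrically embedded in $G$.*

**Theorem B.** *Let $\mathbb K\in\{\mathbb R,\mathbb C,\mathbb H\}$ and $n\ge5$. Let $G\le \mathrm{GL}_n(\mathbb K)$ be a closed connected simple subgroup containing a conjugate of the block subgroup $\mathrm{SO}_0(2,3)\times\{I_{n-5}\}$. Then every lattice in $G$ contains a Zariski dense, quasi-isometrically embedded copy of $\pi_1(S)$.*

Lattices in linear simple groups are virtually torsion free, so both conclusions depend only on the Lie algebra. In particular, Theorem B covers $\mathrm{SL}_n(\mathbb R)$ for all $n\geq4$, because $\mathfrak{sl}_4(\mathbb R)=\mathfrak{so}(3,3)$.

**Corollary.** *Every finite volume manifold covered by an irreducible symmetric space of noncompact type and rank at least three has systolic genus exactly $2$, whatever its systole.*

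The six Lie algebras I do not treat are $\mathfrak{sl}_3(\mathbb R)$, $\mathfrak{sl}_3(\mathbb C)$, $\mathfrak{sl}_3(\mathbb H)$, $\mathfrak e_{6(-26)}$, $\mathfrak g_{2(2)}$ and $\mathfrak g_2(\mathbb C)$. I make no claim about 3-manifold subgroups.

### Method

We use mixing to find one pair of pants in the lattice. Its three boundary elements have large centralizers. We glue the pants to a second copy of itself, using long elements of those centralizers, and prove injectivity by a positivity argument.

Building pants by mixing, and using a drift to keep errors from accumulating, are ideas from [KM]. Twisting a double by centralizing elements goes back to Baumslag and Shalen. The positivity argument is related to the convex projective combination theorems of Danciger–Guéritaud–Kassel.

### Quoted results

Besides standard facts on arithmetic groups [PR], we use the following for a lattice $\Gamma$ in a connected linear simple group $G$ of real rank at least two.

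**Arithmeticity** [Ma]. There are a number field $k$, a simply connected absolutely almost simple $k$-group $\mathbf G$, and an archimedean place $v_0$ with the following properties. The group $\mathbf G(k_{v_0})$ covers $G$ with finite kernel, $\mathbf G$ is compact at the other archimedean places, and the image of $\mathbf G(\mathcal O_k)$ is commensurable with $\Gamma$.

**Exponential mixing** [KlM, §2.4]. Let $a_R$ be a nontrivial $\mathbb R$-diagonalizable one-parameter subgroup. There are $C,\alpha>0$ and a Sobolev norm $\mathcal S$ such that, for $f_1,f_2\in C_c^\infty(\Gamma\backslash G)$ and $R\ge0$,
$$\Big|\int f_1(x)f_2(xa_R)\,dx-\int f_1\int f_2\Big|\le Ce^{-\alpha R}\mathcal S(f_1)\mathcal S(f_2).$$

Sections 2–6 prove Theorem B. Section 7 deduces Theorem A.

## 2. The model

Let $p_1,p_2$ be the standard basis of $\mathbb R^2$. The space $\mathrm{Sym}^2\mathbb R^2$ has basis $e_1=p_1^2$, $u=2p_1p_2$, $e_3=p_2^2$. It carries the $\mathrm{SL}_2(\mathbb R)$-invariant symmetric form $b$ whose nonzero values on this basis are $b(e_1,e_3)=1$ and $b(u,u)=-2$.

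Add an orthogonal plane with basis $u_2,u_4$ and Gram matrix $\left(\begin{smallmatrix}2&3\\3&2\end{smallmatrix}\right)$, on which $\mathrm{SL}_2(\mathbb R)$ acts trivially. The sum has signature $(2,3)$, and we obtain a homomorphism $\phi:\mathrm{PSL}_2(\mathbb R)\to \mathrm{SO}_0(b)$.

Put $e_2=u+u_2$ and $e_4=u+u_4$. These are null vectors with $b(e_2,e_4)=1$. Let $e_5$ span the orthogonal complement of $e_1,\dots,e_4$.

After conjugation, $G$ acts on $V=\mathbb K^n$, with basis $e_1,\dots,e_n$, and contains $\mathrm{SO}_0(b)\times\{I_{n-5}\}$. Scalars act on the right, and norms are Euclidean in this basis. The Lie algebra of $G$ contains
$$X=\mathrm{diag}(1,0,-1,0,0,\dots,0),\qquad Y=\mathrm{diag}(0,1,0,-1,0,\dots,0).$$
Write $X_i,Y_i$ for their diagonal entries. Set
$$a_R=e^{RX}=\phi\begin{pmatrix}e^{R/2}&0\\0&e^{-R/2}\end{pmatrix},\quad w=\phi\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad r=\phi\begin{pmatrix}0&-1\\1&1\end{pmatrix}.$$
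Then $w^2=r^3=1$, $wXw=-X$, and
$$a_Rwr^{-1}=\phi\begin{pmatrix}1&0\\e^{-R}&1\end{pmatrix}a_R.\tag{1}$$

The first four coordinates of $u,u_2,u_4$ are $(0,-2,0,-2)$, $(0,3,0,2)$ and $(0,2,0,3)$. Also $re_1=e_3$, $ru=2e_3-u$ and $re_3=e_1-u+e_3$. The formulas for $r^{-1}$ are the same with $e_1,e_3$ exchanged. So the upper left $4\times4$ blocks of $r$ and $r^{-1}$ are
$$\begin{pmatrix}0&0&1&0\\0&5&2&4\\1&2&1&2\\0&4&2&5\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&2&1&2\\2&5&0&4\\1&0&0&0\\2&4&0&5\end{pmatrix}.\tag{2}$$
The proof rests on two facts: both blocks are nonnegative, and $X$ and $Y$ vanish on the remaining coordinates.

Fix a lattice $\Gamma<G$. Throughout, $R$ is large and
$$q=e^{-R},\qquad \varepsilon=R^{-4}.$$
Constants in $O(\cdot)$ are independent of $R$.

## 3. A framed pair of pants

Let $\Sigma$ be an oriented pair of pants. Its spine $\Theta$ has two vertices and three edges $E_0,E_1,E_2$, oriented from the first vertex to the second. The boundary cycles are $E_k\bar E_{k+1}$ for $k\in\mathbb Z/3$, where a bar denotes reversal. The group $F=\pi_1(\Sigma)$ acts on the trivalent tree $\widetilde\Theta$. Fix a vertex $o$ of this tree over the first vertex of $\Theta$.

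A *line* is an oriented bi-infinite lift of a boundary cycle. Two distinct lines either are disjoint or share exactly one unoriented edge. Each oriented edge $x$ lies in exactly one line $A$, and we write $x\in A$.

Let $x^+$ be the successor of $x$ in its line, and let $x^*$ be the reverse of its predecessor. Thus $(x^+)^*=\bar x$, and $*$ cyclically permutes the three edges leaving a vertex. The stabilizer of $A$ in $F$ is cyclic, generated by an element that sends each $x\in A$ to $x^{++}$. Let $d(x,y)$ be the distance between the initial vertices of $x$ and $y$.

**Proposition 1.** *For all large $R$ there are a homomorphism $\rho:F\to\Gamma$ with Zariski dense image and a map $h$ from oriented edges of $\widetilde\Theta$ to $G$, satisfying $h(fx)=\rho(f)h(x)$, such that:*

* **(F1)** $h(x)^{-1}h(x^*)=r+O(\varepsilon)$.
* **(F2)** $h(x)^{-1}h(x^+)=a_Rl_x$, *where $l_x=1+O(\varepsilon)$ commutes with $X$ and $Y$.*
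* **(F3)** *If $c_A$ is the image of the generator of the stabilizer of $A$, then $Z_\Gamma(c_A)$ is cocompact in $Z_G(c_A)$.*

We need two lemmas.

**Lemma 2.** *There are three cosets of a finite index subgroup of $\Gamma$ with the following property. For any $\gamma_0,\gamma_1,\gamma_2$ in the respective cosets, the elements $c_k=\gamma_k\gamma_{k+1}^{-1}$ generate a Zariski dense subgroup, and each $Z_\Gamma(c_k)$ is cocompact in $Z_G(c_k)$.*

*Proof.* Let $\mathbf H$ be the restriction of scalars of $\mathbf G$ to $\mathbb Q$, so that $\mathbf H(\mathbb R)$ surjects onto $G$ with compact kernel. Let $\Lambda\le\mathbf H(\mathbb Z)$ be a finite index subgroup that maps into $\Gamma$. Choose distinct primes $\ell_0,\dots,\ell_3$, and impose the following conditions on a triple $(\gamma_0,\gamma_1,\gamma_2)$.

At $\ell_k$, for $k=0,1,2$, require $c_k$ to be a regular element of an anisotropic maximal torus over $\mathbb Q_{\ell_k}$. Such tori exist [PR, Theorem 6.21], and the conjugates of their regular elements form an open set accumulating at $1$.

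At $\ell_3$, require $c_0,c_1$ to be close to $1$, with logarithms that generate the Lie algebra. A semisimple Lie algebra in characteristic zero has a nonempty Zariski open set of generating pairs.

Each condition is open and is satisfied by triples arbitrarily close to the identity. By strong approximation, $\Lambda$ has open closure in $\prod_k\mathbf H(\mathbb Q_{\ell_k})$. Hence all four conditions hold on some product of three cosets of a congruence subgroup of $\Lambda$.

For such a triple, $\langle c_0,c_1\rangle$ has open closure in $\mathbf H(\mathbb Q_{\ell_3})$, so it is Zariski dense. The centralizer of $c_k$ is a $\mathbb Q$-anisotropic torus $\mathbf T$, so $\mathbf T(\mathbb R)\cap\Lambda$ is cocompact in $\mathbf T(\mathbb R)$. Now project to $G$. The image of $\mathbf T(\mathbb R)$ has the same Lie algebra as the centralizer of the image of $c_k$, and therefore has finite index in it. ∎

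Let $L=Z_G(X)$, with Lie algebra $\mathfrak l$. Write $g\sim g'$ if $g=\beta g'\beta'$ for elements $\beta,\beta'=1+O(\varepsilon^2)$ of $G$.

**Lemma 3.** *Fix $\xi_1,\xi_2\in\mathfrak l$ with $\xi_1+\xi_2=mY$, $m\ne0$. Suppose $g_i\sim a_Re^{\varepsilon\xi_i}$. For large $R$ there are $b_1,b_2=1+O(\varepsilon)$ in $G$ such that $b_1^{-1}g_1b_2$ and $b_2^{-1}g_2b_1$ both have the form in (F2).*

*Proof.* Let $P^\pm=LU^\pm$ be the opposite parabolic subgroups defined by $X$, with $\mathrm{ad}\,X$ positive on $\mathfrak u^+$. In the chart $\mathfrak u^-$ at the base point of $G/P^+$, the element $a_Re^{\varepsilon\xi_i}$ acts linearly with norm $O(q)$. So, for a suitable constant $C$, both $g_i$ map the closed ball of radius $C\varepsilon^2$ into itself. The same holds for $g_i^{-1}$ on $G/P^-$.

Brouwer's theorem gives points $z_i^\pm\in G/P^\pm$, within $O(\varepsilon^2)$ of the base points, with $g_iz_{i+1}^\pm=z_i^\pm$ (indices modulo $2$). The orbit map $G\to G/P^+\times G/P^-$ is a submersion at $1$. Choose $k_i=1+O(\varepsilon^2)$ with $k_iP^\pm=z_i^\pm$. Then $g_i'=k_i^{-1}g_ik_{i+1}$ lies in $P^+\cap P^-=L$.

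We have $\beta g_i'=a_Re^{\varepsilon\xi_i}\beta'$ for some $\beta,\beta'=1+O(\varepsilon^2)$. Comparing $L$-components in the open cell $U^-LU^+$ gives $g_i'=a_Rl_i$, with $l_i=e^{\varepsilon\xi_i}+O(\varepsilon^2)$. Thus $l_1l_2=e^{\varepsilon Z}$, where $Z=mY+O(\varepsilon)\in\mathfrak l$.

Let $\mathfrak l_0$ be the centralizer of $Y$ in $\mathfrak l$. Since $\mathfrak l=\mathfrak l_0\oplus[Y,\mathfrak l]$, the inverse function theorem gives $Z=\mathrm{Ad}(k)Z_0$, with $k=1+O(\varepsilon)$ in $L$ and $Z_0=mY+O(\varepsilon)$ in $\mathfrak l_0$. Put $b_1=k_1k$ and $b_2=k_2l_1^{-1}k$. The two products in the statement are then $a_R$ and $a_Re^{\varepsilon Z_0}$. ∎

*Proof of Proposition 1.* Let $(m_0,m_1,m_2)=(1,1,-2)$. There are $\lambda_k\in\mathfrak l$ with
$$\lambda_k-w\lambda_{k+1}w=m_kY\qquad(k\in\mathbb Z/3).\tag{3}$$
Indeed, decompose $Y=Y^++Y^-$ into eigenvectors of the involution $\mathrm{Ad}\,w$ of $\mathfrak l$, and put $\lambda_k=\alpha_kY^++\beta_kY^-$. It suffices to solve $\alpha_k-\alpha_{k+1}=m_k$ and $\beta_k+\beta_{k+1}=m_k$. The first system is solvable because $\sum m_k=0$, and the second because $3$ is odd.

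Apply exponential mixing, for the finite index subgroup of Lemma 2, to nonnegative bump functions of integral one and radius $\varepsilon^2$ centered in a fixed compact set. Their Sobolev norms are polynomial in $R$. Hence, for large $R$ and all $g,g'$ in a fixed compact subset of $G$, each of the three cosets contains an element $\gamma\sim ga_Rg'$. Choose $\gamma_k$ in the $k$-th coset with
$$r^{-k}\gamma_kr^{-k}\sim e^{\varepsilon\lambda_k}a_Rw.$$

Label $E_k$ by $\gamma_k$ and $\bar E_k$ by $\gamma_k^{-1}$. Multiplying labels along loops defines $\rho$, and Lemma 2 gives Zariski density and (F3).

For an oriented edge $x$ of the tree, let $\gamma(x)$ be the product of the labels on the path from $o$ to the initial vertex of $x$. Put $h_0(x)=\gamma(x)r^k$ if $x$ covers $E_k$, and $h_0(x)=\gamma(x)r^{-k}$ if $x$ covers $\bar E_k$. Since $E_k^*=E_{k+1}$ and $\bar E_{k+1}^*=\bar E_k$, we have $h_0(x^*)=h_0(x)r$. Moreover,
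$$h_0(x)^{-1}h_0(\bar x)\sim e^{\varepsilon\xi_x}a_Rw,$$
where $\xi_x=\lambda_k$ over $E_k$ and, by inversion, $\xi_x=-w\lambda_kw$ over $\bar E_k$. As $h_0(x^+)=h_0(\bar x)r^{-1}$, equation (1) gives
$$h_0(x)^{-1}h_0(x^+)\sim a_Re^{\varepsilon\xi_x}.$$

By (3), Lemma 3 applies to each boundary cycle. It supplies a correction $1+O(\varepsilon)$ for each of the six oriented edges of $\Theta$. Multiplying $h_0$ on the right by these corrections gives $h$. ∎

## 4. Passing from one line to another

For $v\in V$, write $v^x=h(x)^{-1}v$ for its coordinate vector at $x$. The *ratios of $v$ at $x$* are
$$v^x_i(v^x_j)^{-1},\qquad i\in\{1,3\},\ j\in\{2,4\}.$$
They depend only on the point $[v]$ of the projective space $\mathbb P(V)$.

Each $l_x$ preserves the first four coordinate axes and the span of the other axes. Thus one step along a line multiplies each ratio by $q^{\pm1}$ and by factors $1+O(\varepsilon)$.

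For $\zeta\in\mathbb K^\times$, let $\arg\zeta\in[0,\pi]$ be its angle with the positive real axis. Define
$$\theta(s)=20R^{-2}+R^{-3}\log(1/s),\qquad \Omega=\{\zeta: q/3\le|\zeta|\le1,\ \arg\zeta\le\theta(|\zeta|)\}.$$
When $\mathbb K=\mathbb R$, the set $\Omega$ is the interval $[q/3,1]$, and the angle estimates below are not needed.

Let $\mathcal U\subset\mathbb P(V)$ be the open set of $[v]$ whose first four coordinates are nonzero and whose four ratios $v_iv_j^{-1}$ lie in the interior of $\Omega$.

For a line $A$, define $C_A\subset\mathbb P(V)$ to be the set of all points
$$[h(x)e_k]\quad\text{and}\quad[h(x)(e_i\zeta+e_j)],$$
where $x\in A$, $1\le k\le4$, $i\in\{1,3\}$, $j\in\{2,4\}$ and $\zeta\in\Omega$. The four points of the first kind do not depend on $x$. As $x$ goes to infinity in $A$, the points of the second kind accumulate only at these four points. So $C_A$ is compact.

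Let $N_A(\eta)$ be the set of $v\ne0$ such that, for every $y\in A$, the point $[v^y]$ is within distance $\eta$ of $h(y)^{-1}C_A$.

**Lemma 4.** *For large $R$ there are a nonempty compact set $K\subset\mathcal U$ and constants $\eta,\kappa\in(0,1)$, depending on $R$, with the following property. If $A\ne B$ are lines and $v\in N_B(\eta)$, then there are $x\in A$ and $y\in B$ with*
$$[v^x]\in K,\qquad \|v^x\|\ge\kappa e^{d(x,y)}\|v^y\|.$$

*Proof.* For $[v]\in C_B$ and $y\in B$, write $[v^y]=[e_i\zeta+e_j]$, with $i$ odd, $j$ even and $\zeta\in\mathbb K\cup\{\infty\}$. Put $s=|\zeta|$. Then:

* (a) If $q^2<s<q^{-1}$, then $\arg\zeta\le21.5R^{-2}$.
* (b) If $2q\le s\le1/4$, then $\arg\zeta\le\theta(s)$.

Indeed, this ratio lies in $\Omega$ at some edge of $B$. Comparing moduli shows that in case (a) that edge is within two steps of $y$, and in case (b) it is $y$ itself.

**Case 1: $A$ and $B$ are disjoint.** Let $z_1,\dots,z_k$ be the oriented edges of the shortest path from $A$ to $B$. Let $x\in A$ and $y\in B$ start at its two endpoints. Then $z_1=x^{**}$, $y=(z_k^+)^{**}$, and $z_{m+1}$ is either $z_m^+$ or $(z_m^+)^{**}$. Therefore
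$$h(x)^{-1}h(y)=g_0(a_Rl_{z_1})g_1\cdots(a_Rl_{z_k})g_k,$$
where $g_0,g_k=r^{-1}+O(\varepsilon)$, and each other $g_m$ is $1$ or $r^{-1}+O(\varepsilon)$.

Take $\eta\le R^{-2}$ and $v\in N_B(\eta)$. By (a), after scaling, $v^y$ is within $O(R^{-2})$ of a unit vector that is a nonnegative combination of $e_1,\dots,e_4$. The first row of $r^{-1}$ begins $(1,2,1,2)$, so $|(g_kv^y)_1|\ge\frac12\|v^y\|$. Applying $a_Rl_{z_k}$ gives a multiple of $e_1+O(q)$ of norm at least $\frac14e^R\|v^y\|$.

Every $g_m$ has $(1,1)$ entry $1+O(\varepsilon)$, so this step can be repeated with uniform constants. We obtain $\|v^x\|\ge e^k\|v^y\|$ and $[v^x]=[r^{-1}e_1+O(\varepsilon)]$. By (2), all four ratios are $\frac12+O(\varepsilon)$. So these points lie in a single compact subset of $\mathcal U$.

**Case 2: $A$ and $B$ share an edge.** Let $y\in B$ be that edge. Put $y'=y^+\in B$, $x'=\bar y\in A$ and $x=(x')^+\in A$. Then $y=x^*$ and $x'=(y')^*$, so
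$$g:=h(x)^{-1}h(y)=r+O(\varepsilon),\qquad g':=h(x')^{-1}h(y')=r^{-1}+O(\varepsilon).$$
We also have the exact identity $g'=(a_Rl_{x'})\,g\,(a_Rl_y)$. For $i,j\le4$ it gives $g'_{ij}=e^{R(X_i+X_j)}g_{ij}(1+O(\varepsilon))$.

At each position, at least one of the two blocks in (2) has a nonzero entry. Hence, up to a *factor* $1+O(\varepsilon)$ in each entry, the upper left block of $g$ is
$$\begin{pmatrix}q^2&2q&1&2q\\2q&5&2&4\\1&2&1&2\\2q&4&2&5\end{pmatrix}.\tag{4}$$
The block of $g'$ is the same with the indices $1$ and $3$ exchanged.

We claim that every $[v]\in C_B$ satisfies $[v^x]\in\mathcal U$ or $[v^{x'}]\in\mathcal U$. By the symmetry just noted, it suffices to show that $[v^x]\in\mathcal U$ when $[v^y]=[e_3\zeta+e_j]$ with $j$ even.

If the factors $1+O(\varepsilon)$ in (4) are omitted, the ratios at $x$ are
$$(\zeta+\beta)(2\zeta+\mu)^{-1},\qquad \beta\in\{2q,2\},\quad\mu\in\{4,5\}.$$
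Let $\zeta'$ be one of the true ratios. If $s\le q^2$ or $s\ge q^{-1}$, then $\zeta'$ equals $\beta/\mu$ or $1/2$ up to a factor $1+O(\varepsilon)$. So it lies in the interior of $\Omega$.

Otherwise, (a) gives $\zeta=s(1+\iota+O(R^{-4}))$, where $\iota$ is purely imaginary and $|\iota|=\arg\zeta$. Consequently
$$\zeta'=\frac{s+\beta}{2s+\mu}\big(1+\nu\iota+O(R^{-4})\big),\qquad \nu=\frac{s}{s+\beta}-\frac{2s}{2s+\mu}\in[0,1].$$
The leading fraction lies in $[2q/5,1/2]$, so $q/3<|\zeta'|<1$. It remains to bound the angle.

If $\beta=2$, then $\nu\le1/8$. If $\beta=2q$ and $s\le2q$, then $\nu\le1/2$. If $\beta=2q$ and $s\ge1/4$, then $\nu\le\mu/(2s+\mu)\le10/11$. In all these cases,
$$\arg\zeta'\le\tfrac{10}{11}\cdot21.5R^{-2}+O(R^{-4})<20R^{-2}<\theta(|\zeta'|).$$
In the remaining case, $\beta=2q\le s\le1/4$. Then $|\zeta'|\le2s/3$, and (b) gives
$$\arg\zeta'\le\theta(s)+O(R^{-4})<\theta(s)+R^{-3}\log\tfrac32\le\theta(|\zeta'|).$$
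This proves the claim.

The compact set $C_B$ is thus covered by the open sets $h(x)\mathcal U$ and $h(x')\mathcal U$. So a neighborhood of $C_B$ is covered by $h(x)K\cup h(x')K$ for some compact $K\subset\mathcal U$. There are only finitely many pairs $(A,B)$ in Case 2 modulo $F$. We can therefore choose $K$, $\eta$ and $\kappa$ to work for all of them and for Case 1. ∎

From now on fix $R,\rho,h,K,\eta,\kappa$, and write $N_A=N_A(\eta)$.

## 5. The gluing elements

**Lemma 5.** *Given $M\geq1$, there are elements $t_A\in\Gamma$, one for each line, with $t_{fA}=\rho(f)t_A\rho(f)^{-1}$ and with the following property. If $x\in A$ and $[v^x]\in K$, then*
$$t_A^{\pm1}v\in N_A\qquad\text{and}\qquad\|(t_A^{\pm1}v)^y\|\ge Me^{d(x,y)}\|v^x\|\quad\text{for all }y\in A.$$

*Proof.* It suffices to find a suitable $t_A\in Z_\Gamma(c_A)$ for one line in each $F$-orbit. By (F2), the one-parameter group
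$$\tau(T)=h(x)e^{TY}h(x)^{-1}$$
does not depend on $x\in A$, and it commutes with $c_A$. Fix a compact neighborhood $K'\subset\mathcal U$ of $K$. In Steps 1 and 2, assume $x\in A$, $[v^x]\in K'$ and $\|v^x\|=1$. The first four coordinates of $v^x$ then have modulus at least some $\delta>0$ that depends only on $K'$.

*Step 1: two coordinates dominate.* Let $y\in A$ and $m=d(x,y)$. By (F2), $h(y)^{-1}h(x)=a_{\pm mR}\,l$, where $l$ commutes with $X,Y$ and $\|l^{\pm1}\|\le e^m$. So
$$(\tau(T)v)^y=a_{\pm mR}\,l\,e^{TY}v^x.$$
One coordinate $i\in\{1,3\}$ of this vector has modulus at least $\delta e^{mR-m}$. One coordinate $j\in\{2,4\}$ has modulus at least $\delta e^{|T|-m}$. All the other coordinates together have norm at most $e^m$. Taking the geometric mean of the first two bounds gives
$$\|(\tau(T)v)^y\|\ge\delta e^{|T|/2+m}.\tag{5}$$
It follows that $[(\tau(T)v)^y]$ approaches its projection to the $(i,j)$ coordinate plane as $|T|\to\infty$, uniformly in $x,y,v$.

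*Step 2: for suitable $T$, these projections lie in $C_A$.* The coordinate projections of $V$ do not depend on which edge of $A$ defines them. So it suffices, for each pair $(i,j)$, to find an edge of $A$ at which the $(i,j)$ ratio of $\tau(T)v$ lies in $\Omega$.

Let $\chi_1,\dots,\chi_4\in\mathbb K$ be the first four diagonal entries of $h(x)^{-1}c_Ah(x)=a_{2R}l_xl_{x^+}$. This matrix takes at most two values as $x$ ranges over $A$. Put $D=\log|\chi_i|-\log|\chi_j|$, which is nonzero.

Let $\zeta$ be the $(i,j)$ ratio of $v$ at $x$. For $N\in\mathbb Z$, the ratio of $\tau(T)v$ at the edge $2N$ steps before $x$ is
$$e^{-TY_j}\chi_i^N\zeta\chi_j^{-N}.\tag{6}$$
Take $N$ to be the integer nearest to $TY_j/D$. Suppose that
$$\frac TD,\qquad\frac{T\arg\chi_i}{2\pi D},\qquad\frac{T\arg\chi_j}{2\pi D}$$
are all close to integers. Then $e^{ND-TY_j}$, $(\chi_i/|\chi_i|)^N$ and $(\chi_j/|\chi_j|)^N$ are close to $1$, so (6) is close to $\zeta$. Since $\zeta$ ranges over a compact subset of the interior of $\Omega$, the value (6) then lies in $\Omega$.

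Only finitely many frequencies occur here. Hence there are $\omega\in\mathbb R^J$, a symmetric neighborhood $W_0$ of $0$ in $\mathbb R^J/\mathbb Z^J$, and $T_0$, such that
$$|T|\ge T_0,\quad T\omega\in W_0\quad\Longrightarrow\quad\tau(T)v\in N_A(\eta/2).\tag{7}$$

*Step 3: returning to the lattice.* By (F3), the space $Z_G(c_A)/Z_\Gamma(c_A)\times\mathbb R^J/\mathbb Z^J$ has a finite measure of full support that is invariant under the flow $(\tau(T),T\omega)$. Let $W$ be a symmetric identity neighborhood in $Z_G(c_A)$. Poincaré recurrence gives arbitrarily large $T$ with $T\omega\in W_0$, together with $\beta,\beta'\in W$, such that
$$t_A:=\beta\,\tau(T)\,\beta'\in Z_\Gamma(c_A).$$
Its inverse has the same form with $-T$ in place of $T$.

An element $\beta\in W$ commutes with $c_A$, so $h(y)^{-1}\beta h(y)$ takes at most two values for $y\in A$. We may therefore choose $W$, before choosing $T$, so small that all these matrices map $K$ into $K'$, move points of $\mathbb P(V)$ by less than $\eta/2$, and change norms by a factor of at most $2$. For large $T$, the lemma now follows from (5) and (7). ∎

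## 6. Proof of Theorem B

Apply Lemma 5 with $M=e/\kappa$.

The surface $S$ is the double of $\Sigma$. The orbifold obtained by making $\partial\Sigma$ a mirror has fundamental group
$$\Pi=\Big(\mathop{\ast}_{A}\langle\sigma_A\mid\sigma_A^2\rangle\Big)\rtimes F,\qquad f\sigma_Af^{-1}=\sigma_{fA},$$
where $A$ runs over all lines. Its index two subgroup $\pi_1(S)$ consists of the elements
$$\gamma=\sigma_{A_1}\cdots\sigma_{A_m}f\qquad(m\ge0\text{ even},\ f\in F).$$
Define
$$\hat\rho(\gamma)=t_{A_1}t_{A_2}^{-1}\cdots t_{A_{m-1}}t_{A_m}^{-1}\rho(f).$$
Deleting a subword $\sigma_A\sigma_A$ does not change the right side. Together with the equivariance of the $t_A$, this shows that $\hat\rho:\pi_1(S)\to\Gamma$ is a well-defined homomorphism. Its image contains $\rho(F)$, so it is Zariski dense.

Write $\gamma$ as above with $A_k\ne A_{k+1}$. Three lines pass through each vertex. So we can choose $A_0$ through $o$ and $A_{m+1}$ through $fo$ such that consecutive terms of $A_0,\dots,A_{m+1}$ are distinct. Let $y_0\in A_0$ start at $o$, and let $x_{m+1}\in A_{m+1}$ start at $fo$.

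Choose a vector $v_{m+1}$ with $[v_{m+1}^{x_{m+1}}]\in K$. Define
$$v_{k-1}=t_{A_k}^{(-1)^{k+1}}v_k\qquad(k=m+1,\dots,0).$$
Applying Lemmas 5 and 4 alternately gives edges $x_k\in A_k$, for $k=m,\dots,0$, such that
$$[v_k^{x_k}]\in K,\qquad\|v_k^{x_k}\|\ge e^{1+d(x_k,x_{k+1})}\|v_{k+1}^{x_{k+1}}\|.$$
One more application of Lemma 5 gives
$$\|v_{-1}^{y_0}\|\ge e^{\mathcal L}\|v_{m+1}^{x_{m+1}}\|,\qquad\mathcal L=m+1+d(y_0,x_0)+\sum_{k=0}^md(x_k,x_{k+1}).$$

The vector $v_{m+1}^{x_{m+1}}$ is sent to $v_{-1}^{y_0}$ by the matrix
$$\big(h(y_0)^{-1}t_{A_0}^{-1}\big)\;\hat\rho(\gamma)\;\big(t_{f^{-1}A_{m+1}}h(f^{-1}x_{m+1})\big).$$
The two outer factors belong to a finite set independent of $\gamma$. Hence $\log\|\hat\rho(\gamma)\|\ge\mathcal L-C$ for a constant $C$.

For each $k$, choose $f_k\in F$ with $f_ko$ within distance one of the initial vertex of $x_k$. Then $\sigma_{A_k}=f_k\sigma_k'f_k^{-1}$, with $\sigma_k'$ in a fixed finite set. Substituting this in $\gamma$ shows that the word length of $\gamma$ in $\Pi$ is at most a constant times $\mathcal L$. The same then holds for its word length $|\gamma|$ in the finite index subgroup $\pi_1(S)$. After enlarging $C$,
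$$\log\|\hat\rho(\gamma)\|\ge|\gamma|/C-C\qquad\text{for all }\gamma\in\pi_1(S).$$
Thus $\hat\rho$ is a quasi-isometric embedding into $G$. Its kernel is finite, and therefore trivial, since $\pi_1(S)$ is torsion free. ∎

## 7. Proof of Theorem A

Theorem B applies to the standard representations of:

* $\mathrm{SL}_n(\mathbb K)$, $\mathrm{SO}_n(\mathbb C)$ and $\mathrm{SO}^*(2n)$, for $n\ge5$;
* $\mathrm{SO}_0(p,p')$, $\mathrm{SU}(p,p')$ and $\mathrm{Sp}(p,p')$, for $p\ge2$ and $p'\ge3$.

For $\mathrm{SO}^*(2n)\le\mathrm{GL}_n(\mathbb H)$, use the skew-Hermitian form $iQ$, with $Q$ real symmetric of signature $(2,n-2)$. The low rank isomorphisms with orthogonal algebras also cover $\mathfrak{sl}_4(\mathbb R)$, $\mathfrak{sl}_4(\mathbb C)$, $\mathfrak{sp}_4(\mathbb R)$, $\mathfrak{sp}_4(\mathbb C)$, $\mathfrak{su}(2,2)$ and $\mathfrak{so}^*(8)$.

For each remaining group, take $k,\mathbf G,v_0$ from the arithmeticity theorem. We will find a semisimple $k$-subgroup $\mathbf G'$ for which $\mathbf G'(k_{v_0})$ is a smaller simple group satisfying the hypothesis of Theorem A. By the Borel–Harish-Chandra theorem, $\Gamma$ meets the image of $\mathbf G'(k_{v_0})$ in a lattice. Semisimple subgroups are quasi-isometrically embedded, so induction on dimension then finishes the proof.

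We use the following facts. Let $\mathbf X$ be a homogeneous space of the simply connected group $\mathbf G$ over $k$, with connected reductive geometric stabilizer $\bar H$.

1. If $\bar H$ is semisimple, then $\mathbf X(k_v)\ne\emptyset$ at every finite place $v$ [Bo, §7].
2. If the center of $\bar H$ has dimension at most one and $\mathbf X(k_v)\ne\emptyset$ for all $v$, then $\mathbf X(k)\ne\emptyset$ [Bo, §7].
3. If $\mathbf X(k)\ne\emptyset$, then it meets every $\mathbf G(k_{v_0})$-orbit in $\mathbf X(k_{v_0})$. This holds because $H^1(k,\cdot)\to\prod_{v\mid\infty}H^1(k_v,\cdot)$ is surjective for the connected stabilizer and injective for $\mathbf G$ [PR, Proposition 6.17 and Theorem 6.6].

**The exceptional algebras, and $\mathfrak{sp}_{2n}(\mathbb R)$ and $\mathfrak{sp}_{2n}(\mathbb C)$ for $n\ge3$.** Let $\mathbf X$ be the conjugacy class of $\alpha^\vee(-1)$, where $\alpha$ is a long root. It is invariant under all automorphisms, so it is defined over $k$. In types $C_n,F_4,E_6,E_7,E_8$, its stabilizer is connected and semisimple, of type $A_1$ times $C_{n-1},C_3,A_5,D_6,E_7$ respectively.

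The class has points at all compact places. It also has points at $v_0$. If $v_0$ is real, the classification of symmetric pairs [Ber] provides a real form of the stabilizer whose larger factor is $\mathfrak g'$ in the table below. The nontrivial central element of its $A_1$ factor is a point of $\mathbf X(k_{v_0})$.

| $\mathfrak g$ | $\mathfrak g'$ | $\mathfrak g$ | $\mathfrak g'$ |
|---|---|---|---|
| $\mathfrak{sp}_{2n}(\mathbb R)$ | $\mathfrak{sp}_{2n-2}(\mathbb R)$ | $\mathfrak e_{7(7)}$ | $\mathfrak{so}(6,6)$ |
| $\mathfrak f_{4(4)}$ | $\mathfrak{sp}_6(\mathbb R)$ | $\mathfrak e_{7(-5)}$ | $\mathfrak{so}^*(12)$ |
| $\mathfrak e_{6(6)}$ | $\mathfrak{sl}_6(\mathbb R)$ | $\mathfrak e_{7(-25)}$ | $\mathfrak{so}(2,10)$ |
| $\mathfrak e_{6(2)}$ | $\mathfrak{su}(3,3)$ | $\mathfrak e_{8(8)}$ | $\mathfrak e_{7(7)}$ |
| $\mathfrak e_{6(-14)}$ | $\mathfrak{su}(2,4)$ | $\mathfrak e_{8(-24)}$ | $\mathfrak e_{7(-25)}$ |

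Facts 1–3 give a $k$-point in the chosen orbit at $v_0$. Let $\mathbf G'$ be the larger factor of its centralizer. It is defined over $k$ because the two factors have different types.

**The algebra $\mathfrak{sp}(2,2)$.** Here $\mathbf G$ is the unitary group of a Hermitian form of rank four over a totally definite quaternion algebra. Diagonalize the form, with entries in $k$. The same diagonal form over a quadratic subfield defines a subgroup $\mathbf G'$ with $\mathbf G'(k_{v_0})=\mathrm{SU}(2,2)$.

**The algebra $\mathfrak{sl}_4(\mathbb H)$.** Here $\mathbf G$ has type $A_7$ and $k$ is totally real. For $m\in k^\times$, let $\mathbf X_m\subset\mathrm{Lie}\,\mathbf G$ be the adjoint orbit of $\mathrm{diag}(\sqrt m\,I_4,-\sqrt m\,I_4)$. It is defined over $k$, with geometric stabilizer $\mathrm S(\mathrm{GL}_4\times\mathrm{GL}_4)$. It has local points as follows.

* At a finite place where $\mathbf G$ is quasi-split, every $m$ works. The group contains split $\mathrm{Sp}_8\supset\mathrm{SL}_2^4$, and we take four copies of $\left(\begin{smallmatrix}0&m\\1&0\end{smallmatrix}\right)$.
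* At another finite place of inner type, every nonsquare $m$ works. Every quadratic field extension of $k_v$ embeds in a central simple $k_v$-algebra of degree eight.
* At another finite place of outer type, $\mathbf G$ is the special unitary group of a diagonal Hermitian form over some $k_v(\sqrt a)$. Every $m$ in the square class of $a$ works, using a diagonal matrix.
* At the real places, where the group is $\mathrm{SU}(8)$ or $\mathrm{SL}_4(\mathbb H)$, every negative $m$ works.

These are finitely many conditions on local square classes, so some $m\in k^\times$ satisfies all of them. Fact 2 gives a point of $\mathbf X_m(k)$. The derived group $\mathbf G'$ of its centralizer has $\mathbf G'(k_{v_0})=\mathrm{SL}_4(\mathbb C)$.

By the classification of real simple Lie algebras, this covers every case of Theorem A. ∎
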